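\documentclass[11pt]{article}
\usepackage[a4paper,scale=0.78]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cc}{\mathsf c}
\newcommand{\rr}{\mathsf r}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{\bf Quantitative Struwe decomposition for sign-changing functions:\\ Sobolev and fractional trace inequalities with even exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a quantitative form of Struwe's decomposition with no assumption on the sign of the function and none on the bubbles. Let $n=3$ or $4$. Every $u$ in a bounded subset of $\dot H^1(\R^n)$ satisfies
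\[
\Big\|u-\sum_{i=1}^\nu W_i\Big\|_{\dot H^1}\le C\,\big\|\Delta u+|u|^{\frac4{n-2}}u\big\|_{H^{-1}}^{\theta}
\]
for some exact, possibly sign-changing and degenerate, solutions $W_i$ of the Yamabe equation. Their interactions obey the same bound, and $C,\theta>0$ depend only on the energy bound. The same holds for the Escobar trace inequality on $\R^3_+$, and for every fractional Sobolev or Sobolev trace inequality, of any order and codimension, whose critical exponent is an even integer. The proof reduces the equation along an arbitrary bubble tree to a finite system with Gevrey expansions in the neck lengths, and establishes a \L ojasiewicz distance inequality for such systems.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background and motivations}

For $n\ge3$, the normalized critical points of the Sobolev inequality are the solutions of
\begin{equation}\label{yamabe}
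\Delta u+|u|^{\frac4{n-2}}u=0,\qquad u\in\dot H^1(\R^n).
\end{equation}
By Struwe's global compactness theorem \cite{Struwe}, a bounded sequence that solves \eqref{yamabe} up to a vanishing error in $H^{-1}$ is, along a subsequence, asymptotic to a sum of weakly interacting exact solutions. This theorem has no sign hypothesis. The stability problem for critical points asks for a rate: does a power of the error control the distance to such a sum?

For nonnegative functions the answer is known. Ciraolo, Figalli and Maggi \cite{CFM} treated one bubble. Figalli and Glaudo \cite{FG} obtained a linear bound for several bubbles when $n\le5$, and Deng, Sun and Wei \cite{DSW} found the sharp rates when $n\ge6$. Fractional versions are proved in \cite{Aryan,DK,CKW}. For the Escobar trace inequality \cite{Escobar}, Zhang, Zhou and Zou \cite{ZZZ} proved the qualitative decomposition for functions of arbitrary sign. They quantified it near positive bubbles, when there is one bubble or $n=3$. A one-bubble estimate for the $L^p$ trace inequality was recently given in \cite{YZ}. These results rest on the fact that the bubbles are explicit and nondegenerate and, when there are several, that all interactions have the same sign.

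None of this is available for sign-changing functions. Equation \eqref{yamabe} has many nodal solutions \cite{Ding,DMPP}, and they are not classified. Their nondegeneracy in the sense of \cite{DKM} is known only for particular families \cite{MW,NP,LS}. Moreover, interactions can cancel. A bubbling configuration may therefore have an error much smaller than the interaction of its bubbles. If the error is smaller than every power of the interaction, one has to construct a new exact solution nearby.

Near one fixed solution of an analytic equation, Simon's method \cite{Simon} overcomes degeneracy. In the presence of bubbling, \L ojasiewicz inequalities have been obtained for simple bubble trees \cite{MRS}, for isolated bubbles \cite{RWW}, and for standard bubbles on bounded domains \cite{JXZ}. These do not cover arbitrary trees of unknown solutions, which is what the general form of Struwe's theorem requires.

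\subsection{Problem setup and main results}

We work in the setting of \cite{EL,ZZZ}. Let $0\le m<n$ and $\frac m2<\alpha<\frac n2$. Let $D_\alpha(\R^n)$ be the real homogeneous Sobolev space with norm $\|(-\Delta)^{\alpha/2}f\|_{L^2}$, and let $\tau_m$ be the restriction to $\R^{n-m}$. The trace inequality says that $\tau_m$ is bounded from $D_\alpha(\R^n)$ to $L^q(\R^{n-m})$, where
\[
q=\frac{2(n-m)}{n-2\alpha},\qquad p=q-1 .
\]
The case $m=0$ is the fractional Sobolev inequality. Put
\[
\mathcal J(f)=\frac12\|f\|_{D_\alpha}^2-\frac1q\int_{\R^{n-m}}|\tau_mf|^q,\qquad \Gamma(f)=\|\mathcal J'(f)\|_{D_\alpha^*}.
\]

\begin{theorem}\label{main}
Assume that $q$ is an even integer. For every $E>0$ there are $\theta>0$ and $C>0$, depending only on $n,m,\alpha,E$, with the following property. For every $f\in D_\alpha(\R^n)$ with $\|f\|_{D_\alpha}^2\le E$, there are $\nu\ge0$ and nontrivial critical points $W_1,\dots,W_\nu$ of $\mathcal J$ such that
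\begin{equation}\label{mainest}
\Big\|f-\sum_{i}W_i\Big\|_{D_\alpha}+\sum_{i\ne j}\int_{\R^{n-m}}|\tau_mW_i|^p|\tau_mW_j|+\Big|\|f\|_{D_\alpha}^2-\sum_i\|W_i\|_{D_\alpha}^2\Big|\le C\,\Gamma(f)^\theta .
\end{equation}
\end{theorem}

This covers \eqref{yamabe} in dimensions $3$ and $4$, the critical biharmonic equation in dimensions $5$, $6$ and $8$, and infinitely many orders $\alpha$ for each pair $(n,m)$. The same proof gives a rate in the sign-changing decomposition of \cite{ZZZ} in dimension three.

\begin{theorem}\label{escobar}
For every $E>0$ there are $\theta,C>0$ with the following property. For every $u\in\dot H^1(\R^3_+)$ with $\|\nabla u\|_{L^2}^2\le E$, there are finite energy solutions $W_1,\dots,W_\nu$ of
\[
\Delta W=0\ \text{ in }\R^3_+,\qquad \partial_tW=-W^3\ \text{ on }\partial\R^3_+,
\]
such that
\[
\Big\|\nabla u-\sum_i\nabla W_i\Big\|_{L^2}+\sum_{i\ne j}\int_{\partial\R^3_+}|W_i|^3|W_j|
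\le C\bigg(\sup_{\|\nabla v\|_{L^2}=1}\Big\{\int_{\R^3_+}\nabla u\cdot\nabla v-\int_{\partial\R^3_+}u^3v\Big\}\bigg)^{\theta}.
\]
\end{theorem}

\begin{remark}
The $W_i$ need not be the profiles of Struwe's theorem. A whole cluster of profiles may be replaced by a single exact solution.
\end{remark}

\begin{remark}
The result has two limitations. The proof is by contradiction and does not give the value of $\theta$. It also needs $q$ to be even, which is exactly the condition for $|u|^{p-1}u$ to be analytic at $u=0$. Simon's method needs analyticity even near a single solution. We prove nothing for other $q$.
\end{remark}

The proof distinguishes two regimes. If the error is at least a power of the smallest ratio of scales in the bubble tree, we cut the longest neck and use induction. Otherwise we find an exact solution nearby. To do so we reduce the equation to a finite system $G(x,T)=0$, where $T$ lists the neck lengths. We cannot expect $G$ to be analytic at $T=\infty$. It has a possibly divergent expansion in the $e^{-T_i}$, whose coefficients are polynomials in $T$. Theorem \ref{loj} is a \L ojasiewicz inequality for such systems.

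Several ideas in the proof of Theorem \ref{loj} come from elsewhere. The use of the Phragm\'en--Lindel\"of principle for expansions of this type is due to Ilyashenko \cite{Il}. Kaiser, Rolin and Speissegger \cite{KRS} treated several variables when the polynomial factors are absent. Ultraproducts were applied to approximation theorems in \cite{BDLD}, the field $\mathbb L$ below is Robinson's \cite{Ro}, and the choice of a Jacobian of maximal rank follows Wilkie \cite{Wi}.

\subsection{Structure of the paper}

Section \ref{sec2} contains the integral form of the equation and the definition of Dulac functions. Section \ref{sec3} proves the finite dimensional inequality and does not use the equation. Section \ref{sec4} treats a single neck, and Section \ref{sec5} a whole bubble tree. The main theorems are proved in Section \ref{sec6}.

\medskip
\noindent\textbf{Notations.} The letters $c,C$ denote positive constants that may change from line to line. We write $a\lesssim b$ for $a\le Cb$, and $a\approx b$ for $a\lesssim b\lesssim a$. Sequences are indexed by $k$, and we pass to subsequences without comment. The notation introduced in Section \ref{sec3} is local to that section.

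\section{Preliminaries}\label{sec2}

From now on $q\ge4$ is even. Set $N=n-m$, $\beta=\alpha-\frac m2$ and $\sigma=\frac Nq=\frac N2-\beta$. If $\tau_m^*:L^{q/p}\to D_\alpha$ is the adjoint of $\tau_m$, then
\[
\Gamma(f)=\|f-\tau_m^*(\tau_mf)^p\|_{D_\alpha}.
\]
Integrating over the normal frequencies, as in \cite{EL}, shows that $I=\tau_m\tau_m^*:L^{q/p}\to L^q$ is a positive multiple of $(-\Delta)^{-\beta}$. Its kernel is $c_0|\xi-\xi'|^{-2\sigma}$. The same is true for the trace on $\dot H^1(\R^3_+)$, with $N=2$ and $q=4$.

By a \emph{solution} we mean a function $w\in L^q(\R^N)$ with $w=I(w^p)$. Then $\tau_m^*(w^p)$ is a critical point of $\mathcal J$ with trace $w$. Since $I$ is bounded, there is $e_0>0$ such that $\|w\|_q^q\ge e_0$ for all nontrivial solutions. We put
\[
\res(u)=\|u-I(u^p)\|_q .
\]

\begin{lemma}\label{known}
Let $u_k$ be bounded in $L^q(\R^N)$.
\begin{itemize}
\item[(1)] If $\res(u_k)\to0$, then along a subsequence
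\[
u_k=\sum_{i=1}^\nu\lambda_{i,k}^{-\sigma}w_i\big((\cdot-y_{i,k})/\lambda_{i,k}\big)+o(1)\quad\text{in }L^q,
\]
where the $w_i$ are nontrivial solutions and $\frac{\lambda_{i,k}}{\lambda_{j,k}}+\frac{\lambda_{j,k}}{\lambda_{i,k}}+\frac{|y_{i,k}-y_{j,k}|}{\lambda_{i,k}}\to\infty$ for $i\neq j$.
\item[(2)] Let $O$ be open. If $u_k$ converges in $L^q_{\rm loc}(O)$ and $u_k-I(u_k^p)\to0$ in $C^\infty_{\rm loc}(O)$, then $u_k$ converges in $C^\infty_{\rm loc}(O)$. In particular, solutions and their Kelvin transforms are smooth.
\end{itemize}
\end{lemma}

\begin{proof}[\bf Proof of Lemma \ref{known}]
Both facts are standard. For (1), apply G\'erard's profile decomposition \cite{Ge} to $I(u_k^p)$, which is bounded in $\dot H^\beta$. The profiles are weak limits of rescalings, so they are solutions by local compactness. Their squared norms are summable, so only finitely many are nontrivial.

For (2), the norm of $|u_k|^{p-1}$ in $L^{N/(2\beta)}$ is uniformly small on small balls in $O$. Under this condition \cite[Theorem 1.3]{Li} bounds $u_k$ in $L^r_{\rm loc}(O)$ for every $r<\infty$. Schauder estimates for $I$ then bound all derivatives.
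\end{proof}

\noindent\textbf{Cylindrical coordinates.} Write $\xi=y+r_0e^{\pm t}\omega$ with $\omega\in\mathbb S^{N-1}$, and $\mathbf u(t,\omega)=|\xi-y|^\sigma u(\xi)$. Then $I(u^p)$ becomes $\int_\R\mathcal K(t-t')\mathbf u(t')^p\,dt'$, where $\mathcal K(t)$ has kernel $c_0(2\cosh t-2\omega\cdot\omega')^{-\sigma}$. By the generating function of the Gegenbauer polynomials,
\begin{equation}\label{modes}
\mathcal K(t)=\sum_{\ell\ge0}e^{-\mu_\ell|t|}A_\ell,\qquad\mu_\ell=\sigma+\ell,
\end{equation}
where $A_\ell$ has kernel $c_0C_\ell^\sigma(\omega\cdot\omega')$. Note that $q\mu_\ell$ is a positive integer. The range of $A_\ell$ lies in the space $\mathcal P_\ell$ of restrictions of homogeneous polynomials of degree $\ell$.

For $N\ge2$, the connection formula \cite[18.18.16]{DLMF} shows that $A_\ell$ acts on spherical harmonics of degree $\ell-2j$ as a fixed multiple of
\[
\frac{(\sigma)_{\ell-j}}{(N/2)_{\ell-j}}\,\frac{(1-\beta)_j}{j!}=O(\mu_\ell^{-\beta}).
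\]
For $N=1$ we have $|C^\sigma_\ell(\pm1)|=(2\sigma)_\ell/\ell!=O(\mu_\ell^{-2\beta})$. Hence, in the operator norm of any $H^j(\mathbb S^{N-1})$,
\begin{equation}\label{sum}
\sum_\ell\|A_\ell\|/\mu_\ell<\infty .
\end{equation}
Let $B=H^N(\mathbb S^{N-1})$, which is an algebra of continuous functions. Let $Y$ be the space of sequences $a=(a_\ell)$ with $a_\ell\in\mathcal P_\ell$ and $\|a\|=\sum\|a_\ell\|_B<\infty$.

\medskip
\noindent\textbf{Dulac functions.} Fix $\rho>0$, $T_0\ge2$ and $\kappa\ge6$, and let $\Omega=\{T\in\C:|\arg(T-T_0)|<\pi/4\}$. Let $\mathcal E_\kappa$ be the space of holomorphic functions $E$ on $\Omega$ with the following property. There are polynomials $p_M$ of degree at most $M$ such that $\cc_ME=p_M(T)e^{-MT}$ and $\rr_ME=E-\sum_{j<M}\cc_jE$ satisfy
\begin{equation}\label{gevrey}
|\cc_ME|+|\rr_ME|\le C\,(1+M)^{-2}(M+|T|)^{\kappa M}e^{-M\re T}\qquad(M\ge0,\ T\in\Omega).
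\end{equation}
The $p_M$ are unique, and the least $C$ is the norm of $E$. The identity
\[
\rr_M(E\tilde E)=\sum_{j<M}\cc_jE\;\rr_{M-j}\tilde E+\rr_ME\;\tilde E
\]
and the Cauchy product for $\cc_M$ give $\|E\tilde E\|\le C\|E\|\|\tilde E\|$ with an absolute constant.

For a Banach space $X$, complexified if necessary, let $\mathcal D_\kappa(X)$ be the space of functions
\[
\sum_\iota X_\iota\,x^{\mathbf i_\iota}E_{\iota1}(T_1)\cdots E_{\iota d}(T_d),\qquad \sum_\iota\|X_\iota\|_X\,\rho^{|\mathbf i_\iota|}\prod_i\|E_{\iota i}\|_{\mathcal E_\kappa}<\infty,
\]
where $x$ lies in a polydisc of radius $\rho$ and $T\in\Omega^d$. It is a Banach space when normed by the infimum of the last sum. Bounded bilinear maps act on these spaces, with constants independent of $\rho$ and $T_0$.

\begin{definition}
A \emph{Dulac function} is a scalar function, real for real arguments, that belongs to $\mathcal D_\kappa(\C)$ for every $\kappa>6$ whenever $\rho$ is decreased and $T_0$ is increased.
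\end{definition}

Dulac functions form an algebra. It is closed under derivatives, by Cauchy's estimate on discs of radius $c/(M+1)$. Let $\cc_{\mathbf j}$ denote the product of the operators $\cc_{j_i}$ in some of the variables $T_i$. Then $e^{\mathbf j\cdot T}\cc_{\mathbf j}f$ is a polynomial in those variables, whose coefficients are Dulac functions of the others. On every smaller domain,
\begin{equation}\label{gev2}
|\cc_{\mathbf j}f|\le C\prod_i(j_i+|T_i|)^{7j_i}e^{-j_i\re T_i}.
\end{equation}
The same bound holds if some $\cc_{j_i}$ are replaced by $\rr_{j_i}$.

\section{A \L ojasiewicz inequality for Dulac functions}\label{sec3}

We write $\langle T\rangle=1+\sum_iT_i$. The case $d=0$ is allowed.

\begin{theorem}\label{loj}
Let $G$ be a finite tuple of Dulac functions. Let $P_k=(x_k,T_k)$ be real points with $x_k\to0$ and $T_{k,i}\to\infty$ for every $i$. Assume that $e^{L\langle T_k\rangle}G(P_k)\to0$ for every $L$. Then there is $\theta>0$ such that, for infinitely many $k$, there is a real point $Q_k$ with
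\[
G(Q_k)=0,\qquad |P_k-Q_k|\le|G(P_k)|^\theta .
\]
\end{theorem}

We approximate $P_k$ one scale at a time. The main task is to show that a relation which holds to all orders at a given scale holds exactly at a nearby point. For this we move that point to infinity along a curve, on which complex analysis can be used.

\subsection{Scales and deformations}

Fix a nonprincipal ultrafilter on $\mathbb N$. ``For almost every $k$'' means for all $k$ in some member of it. Let $\R^*$ be the real closed field of real sequences modulo equality for almost every $k$. Then $P=(P_k)$ is a point with coordinates in $\R^*$. We write $a\ll b$ if $a/b$ is infinitesimal. The constants $c,C,L,W$ and the exponents $\gamma$ are ordinary real numbers.

A \emph{family} is a sequence $h=(h_k)$ of real-analytic functions of $t\in[1,\infty)$. Its \emph{initial value} is $h(1)\in\R^*$. Estimates for families are always uniform in $t$. For instance, $h=o(1)$ means that $\sup_t|h_k(t)|\to0$ along the ultrafilter.

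Given positive increasing families $s_0=t,s_1,\dots,s_r$, consider the discs
\[
\{\zeta\in\C:|\zeta-t|<W/s_r'(t)\},\qquad t\ge1 .
\]
A property holds \emph{on the discs} if, for each $W$, it holds on all of them for almost every $k$. A family $\epsilon$ is \emph{negligible} if it is holomorphic with $\epsilon,\epsilon'=o(1)$ on the discs. A family is \emph{regular} if it has the form
\[
\pm c\,e^{\gamma_1s_1+\dots+\gamma_rs_r}(1+\epsilon),\qquad\epsilon\text{ negligible}.
\]

\begin{definition}
The families $s_0,\dots,s_r$ form a \emph{frame} if $1\ll s_1(1)\ll\dots\ll s_r(1)$ and, for $1\le j\le r$:
\begin{itemize}
\item[(a)] $s_j/s_{j-1}$ is nondecreasing and $s_j'\le s_j^C$;
\item[(b)] $s_j$ is holomorphic and $s_j'(\zeta)=(1+o(1))s_j'(t)$ on the discs;
\item[(c)] $s_j=\lambda t$ or $s_j=\lambda h$, where $h$ is regular and $1\le\lambda\in\R^*$.
\end{itemize}
\end{definition}

By (a), $s_j'/s_{j-1}'\ge s_j/s_{j-1}\gg1$. We record three consequences.

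\smallskip
(R1) Regular families form a multiplicative group. The size of a regular family $h$ is decided by its last nonzero exponent $\gamma_j$. If $h(1)$ is finite, then $h$ is a real constant plus a negligible family, because $s_j'e^{-cs_j}=o(1)$. If $h(1)$ is infinite, then $\gamma_j>0$ and $h'/h=(\gamma_j+o(1))s_j'$ on the discs.

\smallskip
(R2) Let $\varrho\in\R^*$ be positive, infinite, and not comparable to any $s_j(1)$. We can insert it into the frame as $\varrho\, s_j(t)/s_j(1)$, where $j\ge0$ is the last index with $s_j(1)\ll\varrho$. Regular families stay regular. Consequently, after at most one insertion, any nonzero $y\in\R^*$ equals $b(1)(1+o(1))$ with $b$ regular. Indeed, subtract real multiples of the $s_j(1)$ from $\log|y|$ until the remainder is finite or its absolute value can be inserted.

\smallskip
(R3) If $h>0$ is regular and $h(1)\gg s_r(1)$, then $h$ can be appended as $s_{r+1}$. Indeed, $h/s_r$ increases by (c) and (R1), and $h'\lesssim hs_r'\le h^C$. The new discs have radius $o(1/s_r')$, so $h(\zeta)/h(t)=1+o(1)$ on them. Then (b) follows from (R1).

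\medskip
Choose affine coordinates $(x',S_1,\dots,S_b)$ on the $T$-space such that $x'(P)$ is infinitesimal and $1\ll S_1(P)\ll\dots\ll S_b(P)$. To do this, take the largest $T_i$ as the top coordinate, subtract real multiples of it from the others to make them of smaller order, and repeat. At the end, subtract the real limits of the finite coordinates.

Put $X_l=(x,x',S_1,\dots,S_l)$ and $P^l=X_l(P)$. We say that $T_i$ has \emph{level} $l$ if it is a function of $X_l$ but not of $X_{l-1}$. Then $T_i-c_iS_l$ is affine in $X_{l-1}$ for some $c_i>0$. Let $\mathcal R_l$ be the algebra generated by the coordinates of $X_l$, the exponentials of real affine functions of $X_l$, and the Dulac functions of $x$ and the $T_i$ of level at most $l$. It is closed under derivatives. We write $\mathcal R_l(Q)=\{g(Q):g\in\mathcal R_l\}$.

\begin{definition}
Let $Q$ be infinitesimally close to $P^l$, and let $F\subset\R^*$ be finite. A \emph{deformation} of $(Q,F)$ consists of a frame and families $Q(t)$, $F(t)$ with initial values $Q$, $F$, such that:
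\begin{itemize}
\item $Q(t)$ is holomorphic on the discs and takes values in the domain of $\mathcal R_l$;
\item the nonzero elements of $F$ are deformed by regular families;
\item for almost every $k$, \emph{all} polynomials over $\mathcal R_l$ that vanish at $(Q,F)$ vanish at $(Q_k(t),F_k(t))$ for all $t\ge1$.
\end{itemize}
The point $Q$ is \emph{tame of size $s_*$} if $(Q,F)$ has a deformation with $s_r(1)\lesssim s_*$ for every finite $F\subset\mathcal R_l(Q)$.
\end{definition}

In the third condition the set of indices $k$ does not depend on the polynomial. Thus, for each such $k$ and each $t$, we obtain a ring homomorphism $\mathcal R_l(Q)[F]\to\R$. We call it \emph{specialization}. If $Q$ is tame of size $s_*$, then
\begin{equation}\label{size}
\big|\log|y|\big|\lesssim s_*\qquad\text{for all nonzero }y\in\mathcal R_l(Q).
\end{equation}

\subsection{Two algebraic lemmas}

Let $Q$ be tame of size $s_*$, let $s\gg s_*$, and put $z=e^{-s}$. The set of $y\in\R^*$ with $|y|\le e^{cs}$ for all $c>0$ is a convex ring. By \eqref{size} it has a maximal subfield $K$ containing $\mathcal R_l(Q)$. Such a subfield is real closed and maps onto the residue field (see \cite{DL}). So every element of this ring differs from an element of $K$ by $O(z^c)$ for some $c>0$.

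Put
\[
\mathfrak n_s=\{y:|y|\le z^L\text{ for all }L\},\qquad \mathbb L=\{y:|y|\le z^{-L}\text{ for some }L\}/\mathfrak n_s .
\]
The field $\mathbb L$ is real closed, and it is $z$-adically complete by a diagonal argument. Its nonzero elements have the form $az^\gamma(1+z^cy)$, with $a\in K^\times$ and $y$ infinitesimal.

For finitely many variables $u$, let $\mathcal T$ be the ring of formal sums $\sum_\gamma\pi_\gamma(u)Z^\gamma$, where $\pi_\gamma\in K[u]$ and only finitely many exponents lie below any given bound. The least exponent is denoted by $\ord$. An element is a unit if its leading coefficient lies in $K^\times$. Given a tuple $u^0$ of infinitesimals, setting $u=u^0$ and $Z=z$ defines an \emph{evaluation} $\mathcal T\to\mathbb L$. We regard the ring $K[z^\R]$ of finite sums as a subring of both $\mathbb L$ and $\mathcal T$.

\begin{lemma}\label{center}
Let $\mathbb F_0$ be a proper subfield of a real closed field $\mathbb F$. Let $y\in\mathbb F\setminus\mathbb F_0$ have the least possible degree $D\le\infty$ over $\mathbb F_0$. Given finitely many nonzero polynomials $\pi_i$ over $\mathbb F_0$ of degree less than $D$, there are $a\in\mathbb F_0$ and an integer $C$ such that
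\[
|\pi_i^{(j)}(y)|\,|y-a|^j\le C|\pi_i(y)|\qquad\text{for all }i,j.
\]
\end{lemma}

\begin{proof}[\bf Proof of Lemma \ref{center}]
We may discard the constant polynomials. The roots in $\mathbb F$ of the $\pi_i$ and $\pi_i'$ have degree less than $D$, so they lie in $\mathbb F_0$. Among these roots and $0$, let $a$ be nearest to $y$. Each $|\pi_i|$ is monotone on the interval with center $y$ and radius $|y-a|$. On one half of this interval it is therefore at most $|\pi_i(y)|$. Lagrange interpolation on that half gives the claim.
\end{proof}

\begin{lemma}\label{alg}
\begin{itemize}
\item[(1)] For every finite $F\subset K$, the pair $(Q,F)$ has a deformation with $s_r(1)\ll s$.
\item[(2)] For every finite $F\subset\mathbb L$, there are a tuple $u^0$ and a $K[z^\R]$-algebra homomorphism $K[z^\R][F]\to\mathcal T$ which is a right inverse of the evaluation and maps the nonzero elements of $F$ to units.
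\end{itemize}
\end{lemma}

\begin{proof}[\bf Proof of Lemma \ref{alg}]
Let $\mathbb F=K$ in (1) and $\mathbb F=\mathbb L$ in (2). Call a subring good if the assertion holds for all its finite subsets. The rings $\mathcal R_l(Q)$ and $K[z^\R]$, respectively, are good. The fraction field of a good ring is good, by clearing denominators. By Zorn's lemma there is a maximal good subfield $\mathbb F_0$ containing the initial ring.

Suppose that $\mathbb F_0\neq\mathbb F$, and take $y$ and $D$ as in Lemma \ref{center}. We show that $\mathbb F_0[y]$ is good, which is a contradiction. Consider finitely many nonzero elements $\pi_i(y)$ with $\deg\pi_i<D$. If $D<\infty$, let $\pi$ be the minimal polynomial of $y$, and add $\pi'$ to the list. Take $a$ from Lemma \ref{center}. Let $F_0\subset\mathbb F_0$ consist of $a$ and the Taylor coefficients at $0$ and at $a$ of all these polynomials.

(1) Deform $(Q,F_0)$. By (R2), $y=a+b(1)\upsilon$ with $b$ regular and $\upsilon=1+o(1)$. Any inserted scale is $\ll s$, because $y-a\in K^\times$. Divide the polynomial $V\mapsto\pi_i(a+bV)$, with deformed coefficients, by the coefficient whose initial value is largest in modulus. By (R1), the result is a nonzero real polynomial $\bar\pi_i$ plus a polynomial with negligible coefficients. Lemma \ref{center} says that $\bar\pi_i(1)\ne0$. If $D<\infty$, it also says that $1$ is a simple root of the corresponding polynomial $\bar\pi$.

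If $D=\infty$, let $\upsilon(t)=\upsilon$ be constant. Otherwise let $\upsilon(t)$ be the root near $1$ of the deformed polynomial $\pi(a+bV)$. In both cases $\upsilon(t)-1$ is negligible. Put $y(t)=a(t)+b(t)\upsilon(t)$. Then the deformed values $\pi_i(y)$ are regular. Every relation among $Q,F_0,y$ reduces, after division by $\pi$ if $D<\infty$, to a polynomial in $y$ whose coefficients vanish at $(Q,F_0)$. Hence all relations are preserved.

(2) The argument is the same, with units in place of regular families and elements of positive order in place of negligible families. Write $y=a+b\upsilon$ with $b\in K^\times z^\gamma$ and $\upsilon=1+z^c\tilde u^0$. Now $\bar\pi_i\in K[V]$, and again $\bar\pi_i(1)\ne0$. If $D=\infty$, send $\upsilon$ to $1+Z^c\tilde u$, where $\tilde u$ is a new variable. Otherwise send it to the root given by Hensel's lemma. This root evaluates to $\upsilon$, since $1$ is a simple root of $\bar\pi$.
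\end{proof}

\subsection{Passing to the next scale}

Keep $Q,s,z,K$ as above. We consider two cases:
\[
\text{(A)}\quad l'=l,\ \ \bar Q=Q;\qquad\qquad\text{(B)}\quad l'=l+1,\ \ s\in K,\ \ \bar Q=(Q,s).
\]

\begin{proposition}\label{step}
Suppose that $v=P^{l'}-\bar Q=O(z^c)$. Suppose that some coordinates are designated as \emph{moving}, and that every other component of $v$ is $0$ or $\pm z$. Then there is a point $Q'$, tame of size $s$, such that the moving components of $Q'-P^{l'}$ lie in $\mathfrak n_s$ and the others vanish.
\end{proposition}

We use Newton's method in the following form.

\smallskip
(N) Let $H$ be a holomorphic map from a fixed ball about $0$ in $\C^j$ to $\C^j$, and let $z>0$ be small. Assume that $|H|\le z^{-C}$ and $|\det DH(0)|\ge z^C$. There is $C_1=C_1(C,j)$ such that, if $|H(0)|\le z^{3C_1}$, the map $\eta\mapsto\eta-DH(0)^{-1}H(\eta)$ is a contraction of the ball $|\eta|\le z^{C_1}$. Its fixed point $\eta_*$ depends holomorphically on parameters, and $|\eta-\eta_*|\le z^{-C_1}|H(\eta)|$ on that ball.

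\begin{proof}[\bf Proof of Proposition \ref{step}]
\textbf{Step 1: the point $Q'$.} Let $\mathfrak p=\{g\in\mathcal R_{l'}:g(P^{l'})\in\mathfrak n_s\}$. Choose a tuple $H$ of elements of $\mathfrak p$, and equally many moving variables $V''$, such that
\[
J=\det\partial H/\partial V''\notin\mathfrak p .
\]
Take the tuple as long as possible. If it is empty, put $J=1$. By maximality, for every other moving variable $V_i$,
\begin{equation}\label{tangent}
D_ig:=\det\frac{\partial(H,g)}{\partial(V'',V_i)}\in\mathfrak p\qquad\text{for all }g\in\mathfrak p .
\end{equation}
By (N) there is a zero $Q'$ of $H$ that differs from $P^{l'}$ only in the variables $V''$, and only by elements of $\mathfrak n_s$. Thus $g(Q')-g(P^{l'})\in\mathfrak n_s$ for all $g\in\mathcal R_{l'}$.

Fix finitely many $h_i\in\mathcal R_{l'}\setminus\mathfrak p$, one of which is $J$. We shall construct a frame whose last scale has initial value $s$, and a family $Q'(t)$ starting at $Q'$, with two properties. First, the $h_i(Q'(t))$ are regular. Second, for almost every $k$, all $g\in\mathfrak p$ vanish along $Q'_k(t)$. It follows that $\mathfrak p$ is exactly the ideal of functions vanishing at $Q'$, and that $Q'$ is tame of size $s$.

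\smallskip
\textbf{Step 2: a formal solution.} In case (B), each $g\in\mathcal R_{l'}$ has a unique expansion $\sum g_\gamma e^{-\gamma S_{l'}}$ as $S_{l'}\to\infty$, with $g_\gamma\in\mathcal R_l[S_{l'}]$. In case (A) we regard $g$ as its own expansion. Substitute $\bar Q+V$, take Taylor series in $V$, and write $Z$ for $e^{-s}$. This gives a formal series $\hat g(V)$ with coefficients in $K$. The map $g\mapsto\hat g$ is a ring homomorphism that commutes with derivatives. If $\Psi$ is a tuple in $\mathcal T$ of positive order, then $\hat g(\Psi)\in\mathcal T$. By \eqref{gev2} and Taylor's formula, $\hat g(\Psi)$ evaluates to $g(P^{l'})$ if $\Psi$ evaluates to $v$.

Fix $L$ large in terms of $H$ and the $h_i$. Apply Lemma \ref{alg}(2) to the components of $v$ and to the values at $v$ of long truncations of $\hat H$ and the $\hat h_i$. Let $\Psi$ be the image of $v$. A unit has the same order as its value, and $0$ is mapped to $0$. Hence
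\begin{equation}\label{chart}
\ord\Psi\ge c,\qquad\ord\hat H(\Psi)\ge L,\qquad\text{each }\hat h_i(\Psi)\text{ is a unit}.
\end{equation}
The non-moving components of $\Psi$ are $0$ or $\pm Z$. Truncate the moving components beyond a large order $L'+1$, and add $Z^{L'}$ times new variables. Then \eqref{chart} still holds and $\Psi$ is a finite sum. With suitable infinitesimal values of the new variables, $\bar Q+\Psi(u^0,z)=Q'$ exactly in $\R^*$.

Let $F\subset K$ consist of the coefficients of $\Psi$, the leading coefficients of the $\hat h_i(\Psi)$ and their inverses, the coordinates of $\bar Q$, and the numbers $e^{S_j(Q)}$ for $j\le l$. The iteration in (N), started at $\Psi$ and performed in the variables $V''$, converges in $\mathcal T$. Its limit $\hat\psi$ satisfies $\hat H(\hat\psi)=0$ and $\ord(\hat\psi-\Psi)\ge L-C$. It has coefficients in $\mathcal R_l(Q)[F][u]$, and it evaluates to $v$, as every iterate does. We claim that
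\begin{equation}\label{formal}
\hat g(\hat\psi)=0\qquad\text{for all }g\in\mathfrak p.
\end{equation}
Differentiating $\hat H(\hat\psi)=0$ and using Cramer's rule gives
\[
\hat J(\hat\psi)\,\partial_u[\hat g(\hat\psi)]=\sum_i\widehat{D_ig}(\hat\psi)\,\partial_u\hat\psi_i .
\]
Since $\hat J(\hat\psi)$ is a unit, \eqref{tangent} shows that the ideal generated by the $\hat g(\hat\psi)$, $g\in\mathfrak p$, is stable under all $\partial_u$. If it were nonzero, differentiating a leading coefficient would produce a unit in it. This is impossible, because the ideal evaluates to zero. So \eqref{formal} holds.

\smallskip
\textbf{Step 3: the curve.} Deform $(Q,F)$ by Lemma \ref{alg}(1). Append a last scale $s(t)$ with initial value $s$. In case (A) use (R2). In case (B) apply (R3) to the family deforming $s\in F$.

By the choice of $F$ and (R1), we have $x,x'=o(1)$ and $1\ll S_1\ll\dots\ll S_l\ll s$ along $Q(t)$, and the coordinates of $\bar Q$ vary by $O(1)$ on each disc. So the points $\bar Q(\zeta)+V$ with $|V|\le c$ stay well inside the domain of $\mathcal R_{l'}$. Each coefficient $g_\gamma$ is at most $e^{o(s)}$ there, and so is each element of $F(\zeta)$.

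Let $\Psi(t,\tau)$ be obtained from $\Psi$ by specializing the coefficients and setting $u=u^0$ and $Z=e^{-\tau}$. By \eqref{gev2} and Taylor's formula, the function $g(\bar Q(\zeta)+\Psi(\zeta,s(\zeta)))$ has the specialization of $\hat g(\Psi)$ as its asymptotic expansion, uniformly on the discs. Hence \eqref{chart} and (N) give a zero of $H$ of the form
\[
Q'(\zeta)=\bar Q(\zeta)+\psi(\zeta),\qquad\psi(\zeta)=\Psi(\zeta,s(\zeta))+O(e^{-(L-C)s}).
\]
It is holomorphic on the discs and real for real $\zeta$, and $Q'(1)=Q'$. Each $h_i(Q'(\zeta))$ is a regular family times $1+O(e^{-cs})$. By Cauchy's estimate and $s'\le s^C$, this error is negligible. So $h_i(Q'(t))$ is regular.

\smallskip
\textbf{Step 4: the elements of $\mathfrak p$ are doubly exponentially small on the curve.} In this step $t$ is real and $s=s(t)$. For $g\in\mathcal R_{l'}$ and $M\in\mathbb N$ we define a function $g^M(t,\tau,V)$. In case (A) it is $g(\bar Q(t)+V)$. In case (B), write $g$ as a finite sum of terms $g_0e^{-\gamma S_{l'}}f$, with $g_0\in\mathcal R_l[S_{l'}]$ and $f$ a Dulac function. Replace each term by
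\[
g_0\,e^{-\gamma S_{l'}}\sum_{\mathbf j}(\cc_{\mathbf j}f)\,e^{-(\gamma+\mathbf j\cdot\mathbf c)(\tau-s)},
\]
evaluated at $\bar Q(t)+V$. Here $\cc_{\mathbf j}$ acts on the $T_i$ of level $l'$, the sum is over $0\le j_i<M$, and $\mathbf c=(c_i)$.

For these variables $T_i=(c_i+o(1))s$. Put $\delta=\min c_i/100$, and $\delta=1$ in case (A). Let $M\le e^{\delta s}$, $\re\tau\ge s/2$ and $|V|\le c$. Then \eqref{gev2} gives
\begin{equation}\label{tail}
\big|(\cc_{\mathbf j}f)e^{-(\mathbf j\cdot\mathbf c)(\tau-s)}\big|\le Ce^{(\mathbf j\cdot\mathbf c)(s/5-\re\tau)}\le Ce^{-(\mathbf j\cdot\mathbf c)\re\tau/2}.
\end{equation}
Together with the remainder bound in \eqref{gev2}, this yields
\begin{equation}\label{trunc}
|g^M|\le Ce^{C\re\tau},\qquad|g^M(t,s,V)-g(\bar Q(t)+V)|\le Ce^{(C-cM)s}.
\end{equation}

Let $M_0$ be large and $M_0\le M\le e^{\delta s}$. By \eqref{tail}, all but a fixed finite number of the terms of $H^M$ contribute $O(e^{-L\re\tau})$ in total. Expanding the remaining terms and using \eqref{chart}, we find that at $V=\Psi(t,\tau)$
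\[
|H^M|\le e^{-(L-1)\re\tau},\qquad|\det\partial H^M/\partial V''|\ge e^{-C\re\tau}.
\]
So (N) gives a zero $\psi^M(t,\tau)$ of $H^M$, holomorphic for $\re\tau\ge s/2$. By \eqref{trunc} and (N),
\begin{equation}\label{close}
|\psi^M(t,s)-\psi(t)|\le Ce^{(C-cM)s}.
\end{equation}

Fix $W>2\pi/\delta$. The constructions of $\psi$ on the corresponding discs and of all the $\psi^M$ involve only $H$ and $\Psi$. They are valid, and specialization is defined, for all $k$ in one member of the ultrafilter. The conditions on $k$ needed for \eqref{tail} and \eqref{trunc} involve only the coordinates of $\bar Q(t)$. Fix such a $k$, and then take any $g\in\mathfrak p$. Constants may now depend on $k$ and $g$, but not on $t$ or $M$ unless indicated.

Put $\chi(\tau)=g^M(t,\tau,\psi^M(t,\tau))$. Specialization is a ring homomorphism, so it preserves \eqref{formal}. Let $\psi_*$ be a sufficiently long truncation of the specialized $\hat\psi$, with $Z=e^{-\tau}$. The expansions of $H^M$ and $g^M$ agree with the specialized $\hat H$ and $\hat g$ up to order $cM-C$. Therefore $H^M(t,\tau,\psi_*)$ and $g^M(t,\tau,\psi_*)$ are $O_{t,M}(e^{(C-cM)\re\tau})$ as $\re\tau\to\infty$. By (N), the same holds for $\psi_*-\psi^M$, and hence for $\chi$.

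Thus $e^{(cM-C)\tau}\chi(\tau)$ is bounded in the half-plane $\re\tau\ge s/2$. On the boundary line it is controlled by \eqref{trunc}. The Phragm\'en--Lindel\"of principle gives $|\chi(s)|\le Ce^{Cs-cMs/2}$. Now use \eqref{trunc} and \eqref{close}, and take $M=\lfloor e^{\delta s}\rfloor$. We obtain
\begin{equation}\label{double}
|g(Q'_k(t))|\le\exp(-e^{\delta s_k(t)})\qquad\text{for large }t.
\end{equation}

\smallskip
\textbf{Step 5: they vanish.} Define $\varphi$ by $\varphi(s_k(t))=g(Q_k'(t))$. By property (b) of a frame, $s_k$ is univalent on each disc, and the image contains the disc of radius $W/2$ about $s_k(t)$. So $\varphi$ extends holomorphically to the half-strip $\re s>s_k(1)$, $|\operatorname{Im}s|<W/2$, and $e^{-Cs}\varphi$ is bounded there.

The logarithm of the modulus of a nonzero bounded holomorphic function is integrable for harmonic measure. Applied in the upper half of this half-strip, this shows that either $\varphi\equiv0$ or
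\[
\int^\infty e^{-2\pi s/W}\log|\varphi(s)|\,ds>-\infty .
\]
The second alternative contradicts \eqref{double}, since $\delta>2\pi/W$. Hence $g$ vanishes along $Q'_k(t)$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{loj}]
We construct a finite list of tame points. Each point $Q$ has a level $l$ and a size $s_*$. The components of $P^l-Q$ lie in $\mathfrak n_{s_*}$, the non-moving ones vanish, and $S_{l+1}(P)\gg s_*$ if $l<b$. We start with $l=0$, $Q=0$ and $s_*=1$, with all coordinates moving. This point is tame, by constant deformations.

Given $Q$, let $\varrho=-\log|P^l-Q|_\infty\gg s_*$, possibly $\varrho=\infty$.
\begin{itemize}
\item If $l<b$ and $S_{l+1}(P)\lesssim\varrho$, form $K$ for the scale $S_{l+1}(P)$. Choose $s\in K$ with $s-S_{l+1}(P)=O(e^{-cs})$. Apply case (B) of Proposition \ref{step}, and let the new coordinate be moving.
\item Otherwise, if $Q\ne P^l$, put $s=\varrho$. One moving component of $P^l-Q$ equals $\pm z$. Make it non-moving and apply case (A).
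\end{itemize}
Case (B) occurs $b$ times, and case (A) lowers the number of moving coordinates. So the process stops, and it stops at $l=b$ and $Q=P$.

For a point $Q$ of level $b$ and size $s_*$ in the list, \eqref{size} shows that $G(Q)=0$ if and only if $|G(P)|\in\mathfrak n_{s_*}$. The first such point has size $\approx\langle T\rangle$, so it is a zero of $G$ by hypothesis. Let $Q$ be the last zero in the list. If $Q=P$, we are done. Otherwise the next point has size $\varrho=-\log|P-Q|_\infty$ and is not a zero. Hence $|G(P)|\ge|P-Q|^L$ for some $L$.
\end{proof}

\section{The equation on a neck}\label{sec4}

Consider a neck $0<t<L$ of length $L=qT$. By \eqref{modes}, the sources on its two sides enter through two sequences $a,a'\in Y$. The equation on the neck is
\begin{equation}\label{neck}
\mathbf u(t)=\sum_\ell\big(a_\ell e^{-\mu_\ell t}+a'_\ell e^{-\mu_\ell(L-t)}\big)+\int_0^L\mathcal K(t-t')\mathbf u(t')^p\,dt'.
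\end{equation}
The potential in $\{t<0\}$ of all sources in $\{t>0\}$ is $\sum_\ell\mathcal S_\ell e^{\mu_\ell t}$, where
\begin{equation}\label{scatter}
\mathcal S_\ell(T;a,a')=e^{-\mu_\ell L}a'_\ell+\int_0^Le^{-\mu_\ell t}A_\ell\mathbf u(t)^p\,dt .
\end{equation}
We allow $T=\infty$, in which case the terms with $a'$ are omitted.

\begin{proposition}\label{neckprop}
Let $a,a'$ be small, independently of $T$ and $T_0$.
\begin{itemize}
\item[(1)] For $2\le T\le\infty$, equation \eqref{neck} has a solution with
\begin{equation}\label{decay}
\|\mathbf u(t)\|_B\le C(\|a\|+\|a'\|)\,e^{-\frac\sigma2\min(t,L-t)}.
\end{equation}
It is the only solution with small $L^q$ norm. It is Lipschitz in $(a,a')$ for this weighted norm, and $\mathbf u(L\,\cdot)\in L^\infty(0,1;B)$ is Lipschitz in $T<\infty$.
\item[(2)] For each $i$, the map $\mathcal S(T_i;\cdot)$ is analytic from a ball in $\mathcal D_6(Y)^2$ to $\mathcal D_6(Y)$, with radius and bounds independent of $\rho$ and $T_0$. It differs from $\mathcal S(\infty;\cdot)$ by $O(1/T_0)$, and so does its derivative.
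\end{itemize}
\end{proposition}

\begin{proof}[\bf Proof of Proposition \ref{neckprop}]
(1) By \eqref{sum}, $\int e^{\sigma|t|/2}\|\mathcal K(t)\|\,dt<\infty$. So Picard iteration converges in the weighted norm. Uniqueness follows from the boundedness of $I:L^{q/p}\to L^q$. After rescaling the neck to $(0,1)$, the first term in \eqref{neck} is Lipschitz in $L$ for the supremum norm, and the kernel $L\mathcal K(L\,\cdot)$ is Lipschitz in $L$ for the $L^1$ norm.

(2) The first term in \eqref{scatter} is harmless, because $\|e^{-jT}\|_{\mathcal E_6}\le C/T_0$ for all integers $j\ge1$. We expand the second term by iterating \eqref{neck}, and substitute $qt$ for $t$.

\smallskip
\emph{The tree expansion.} The result is a sum over planar rooted trees with $v\ge1$ vertices, each of which meets $q$ edges. The root edge is attached to the end $t=0$. Each leaf edge is attached to one of the two ends and carries some $a_\ell$ or $a'_\ell$. Each of the $v$ other edges $e$, including the root edge, carries some $A_{\ell_e}$. An edge with mode $\ell$ contributes the factor $\exp(-q\mu_\ell\cdot\text{length})$. There are at most $C^v$ trees and choices of ends.

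Split the integral according to the order $0<t_1<\dots<t_v<T$ of the vertices, and put $t_0=0$ and $t_{v+1}=T$. Let $g_j$ be the sum of the integers $q\mu_\ell$ over the edges that cross $(t_j,t_{j+1})$. Each term is then a multilinear expression in the leaves, of norm at most $C^v\prod_e\|A_{\ell_e}\|$, multiplied by
\[
E(T)=(e^{-g_0\cdot}*\dots*e^{-g_v\cdot})(T)=\sum\operatorname{Res}\frac{e^{\zeta T}}{\prod_{j=0}^v(\zeta+g_j)} .
\]
The tree is connected to $t=0$, so $g_j\ge1$ for $j<v$. Put $\Pi=\prod_{j<v}g_j^{-1}$. This is the integral of $\exp(-\sum_{j<v}g_j(t_{j+1}-t_j))$ over $0<t_1<\dots<t_v<\infty$. Dropping the leaves and integrating along the tree gives
\begin{equation}\label{orders}
\sum_{\text{orders}}\Pi\le\prod_e\frac2{q\mu_{\ell_e}} .
\end{equation}

\smallskip
\emph{Counting the poles.} Let $j<j'$. The vertices at $t_{j+1},\dots,t_{j'}$ span a forest. So at least $q(j'-j)-2(j'-j-1)\ge2(j'-j)+2$ edges leave this set, and each of them crosses gap $j$ or gap $j'$. Hence $g_j+g_{j'}\ge2(j'-j)+2$, and
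\begin{equation}\label{count}
\#\{j:g_j\le M\}\le M\qquad(M\ge1).
\end{equation}
In particular, the residue at $-M$ is $e^{-MT}$ times a polynomial of degree at most $M$. This residue is $\cc_ME$, and $|\cc_0E|\le\Pi$.

\smallskip
\emph{The Gevrey bound.} Let $M\ge1$ and $T\in\Omega$. We compute $\cc_ME$ on the circle $|\zeta+M|=1/(2|T|)$, and $\rr_ME$ on the two rays from $-M+\frac12$ with arguments $\pm5\pi/6$. Put $g_j^*=\max(g_j,1)$.

For the at most $2M$ indices with $g_j\le2M$, the ratio $g_j^*/|\zeta+g_j|$ is at most $4M|T|$ on the circle and at most $8M$ on the rays. For the other indices it is at most $2(1+2M/g_j)$. By \eqref{count}, the $i$-th smallest $g_j^*$ is at least $i$. So the product over these other indices is at most
\[
2^{v+1}\prod_{i=1}^{v+1}\Big(1+\frac{2M}i\Big)=2^{v+1}\binom{v+1+2M}{2M}\le4^{v+1+M}.
\]
It follows that
\[
|\cc_ME|\le C^{v+M}\,\Pi\,(4M|T|)^{2M}e^{-M\re T},\qquad|\rr_ME|\le C^{v+M}\,\Pi\,M^{2M}e^{-(M-\frac12)\re T}.
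\]
Now use $4M|T|\le(M+|T|)^2$ and $\rr_M=\cc_M+\rr_{M+1}$. Both $\cc_ME$ and $\rr_ME$ are then bounded by $C^{v+M}\Pi\,(M+|T|)^{4M}e^{-M\re T}$. Comparing with \eqref{gevrey}, we get
\[
\|E-\cc_0E\|_{\mathcal E_6}\le C^v\,\Pi/T_0 .
\]

Finally, sum over the orders by \eqref{orders} and over the modes $\ell_e$ by \eqref{sum}. The sum over the modes of the leaves converges because $\|a\|_{\mathcal D_6(Y)}=\sum_\ell\|a_\ell\|_{\mathcal D_6(\mathcal P_\ell)}$. The trees with $v$ vertices thus give a multilinear map of degree $(p-1)v+1$ and norm at most $C^v$. The terms $\cc_0E=E(\infty)$ add up to $\mathcal S(\infty;\cdot)$, and the rest carries the factor $1/T_0$.
\end{proof}

\section{Reduction along a bubble tree}\label{sec5}

This section proves the dichotomy behind the main theorem.

\begin{proposition}\label{dicho}
Let $u_k$ be bounded in $L^q(\R^N)$, with $\res(u_k)\le\varepsilon_k$ and $0<\varepsilon_k\to0$. Then there is $\theta>0$ such that, along a subsequence, one of the following holds.
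\begin{itemize}
\item[(1)] There are solutions $w^{(k)}$ with $\|u_k-w^{(k)}\|_q\le\varepsilon_k^\theta$.
\item[(2)] There are $u_k',u_k''$ with $u_k'u_k''=0$, such that $\|u_k'\|_q^q$ and $\|u_k''\|_q^q$ are at least $e_0-o(1)$, and
\[
\|u_k-u_k'-u_k''\|_q+\res(u_k')+\res(u_k'')\le\varepsilon_k^\theta .
\]
\end{itemize}
\end{proposition}

\begin{proof}[\bf Proof of Proposition \ref{dicho}]
Apply Lemma \ref{known}(1). If there is no profile, then $u_k\to0$ and $\|u_k\|_q\le\varepsilon_k+C\|u_k\|_q^p$. So (1) holds with $w^{(k)}=0$. Assume now that there is at least one profile. We often omit the index $k$.

\smallskip
\textbf{Step 1: the tree.} To a nonempty set of profiles we attach a vertex with parameters $(y,\lambda)$. Here $y$ is one of their centers, and $\lambda$ is the maximum of their scales and of the distances between their centers. At most one of them has scale $\approx\lambda$. After a fixed translation and dilation, it is the solution attached to the vertex. If there is none, we attach the solution $0$. We group the other profiles according to the limit of $(y_i-y)/\lambda$. The groups are proper subsets, and they define the children of the vertex.

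Starting from all the profiles, we obtain a finite tree with parameters $(y_i,\lambda_i)$ and solutions $w_i$, $0\le i\le d$. By invariance, assume that the root has $(y_0,\lambda_0)=(0,1)$. If $j$ is a child of $i$, then
\[
\lambda_j/\lambda_i\to0,\qquad(y_j-y_i)/\lambda_i=\xi_j+x_j,\qquad x_j\to0 .
\]
The fixed points $\xi_j$ are distinct for distinct children of $i$. Let $O_i$ be their complement in $\R^N$, and put $u^{[i]}(\xi)=\lambda_i^\sigma u(y_i+\lambda_i\xi)$. Then $u_k^{[i]}\to w_i$ weakly in $L^q$ and strongly in $L^q_{\rm loc}(O_i)$. Every edge has a nontrivial profile on each side.

\smallskip
\textbf{Step 2: a smooth error.} The operator $\eta\mapsto pI(w_i^{p-1}\eta)$ is compact on $L^q$. Approximate it by a finite rank operator with range in $C_c^\infty(O_i)$. Rescale these operators by $(y_i,\lambda_i)$, and let $R_k$ be their sum. By Lemma \ref{known}(1), we can arrange that $\|pI(u_k^{p-1}\,\cdot)-R_k\|\le\frac14$ for large $k$. By contraction, the equation
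\[
\eta=I\big((u_k+\eta)^p\big)-u_k-R_k\eta
\]
has a solution with $\|\eta\|_q\le2\varepsilon_k$. We replace $u_k$ by $u_k+\eta$. Then $u_k-I(u_k^p)$ is a sum of rescaled functions of size $O(\varepsilon_k)$, taken from fixed finite dimensional subspaces of the $C_c^\infty(O_i)$. By Lemma \ref{known}(2), $u_k^{[i]}\to w_i$ in $C^\infty_{\rm loc}(O_i)$.

\smallskip
\textbf{Step 3: bodies and necks.} For each $i$, choose cut-off functions $\chi_j$ with disjoint supports, equal to $1$ near the points $\xi_j$ of its children. Put $\Phi_i(\xi)=\xi+\sum_j\chi_j(\xi)x_j$. Then fix a small $r>0$, and define the \emph{body}
\[
\Sigma_i=\{|\xi|\le1/r\}\setminus\bigcup_jB(\xi_j,r).
\]
The space $\R^N$ is the union of the sets $y_i+\lambda_i\Phi_i(\Sigma_i)$, the infinite neck $\{|\xi|>1/r\}$, and the necks
\[
\{\lambda_j/r<|\xi-y_j|<r\lambda_i\},\qquad\text{of length }\ qT_j=\log(r^2\lambda_i/\lambda_j).
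\]
This partition is determined by $x=(x_j)$ and $T=(T_j)$.

At each boundary sphere $h$ of $\Phi_i(\Sigma_i)$ we use cylindrical coordinates with $t=0$ on $h$ and $t>0$ in the neck. We write $\bar h$ for the other end of this neck and $qT_h$ for its length. Let $X_i$ be the space of continuous functions on $\Sigma_i$ with finite norm
\[
\|u\|_{L^\infty}+\sum_h\sum_{j=0}^N\ \sup_{-1<t<0}(1+t)^j\|\mathbf u(t)\|_{H^j(\mathbb S^{N-1})}.
\]
It is an algebra, by the Moser product estimate. We need four linear operators. In their definition, functions on $\Sigma_i$ are transported to $\Phi_i(\Sigma_i)$ by $\Phi_i$.
\begin{itemize}
\item For $g\in X_i$, $\mathcal I_ig$ is the restriction to the body of the potential of $g$.
\item $\mathcal M_hg$ is the sequence $a$ for which this potential equals $\sum a_\ell e^{-\mu_\ell t}$ in the region $t>0$ of $h$.
\item For $b\in Y$, $\mathcal O_hb$ is the restriction to the body of the field $\sum b_\ell e^{\mu_\ell t}$, defined in the region $t<0$ of $h$.
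\item For another boundary sphere $h'$ of the body, $\mathcal M_{h'h}b$ is the sequence $a$ for which this field equals $\sum a_\ell e^{-\mu_\ell t}$ in the region $t>0$ of $h'$.
\end{itemize}
We claim that for small $r$ these operators are bounded between the spaces $X_i$ and $Y$ and are holomorphic in $x$ near $0$. We also claim that $\mathcal I_i$ and $\mathcal M_h$ are compact at $x=0$.

Let $x=0$, and let $\mathbf g$ be the source in the cylindrical coordinates of $h$. We use $1+t\le(1+t')_++|t-t'|$ and $\|A_\ell\|_{H^{j'}\to H^j}\lesssim\mu_\ell^{j-j'}\|A_\ell\|$ for $j'\le j$. For $-1<t\le0$ they give
\[
(1+t)^j\int_{-\infty}^0e^{-\mu_\ell|t-t'|}\|A_\ell\mathbf g(t')\|_{H^j}\,dt'\lesssim\frac{\|A_\ell\|}{\mu_\ell}\|g\|_{X_i}.
\]
By \eqref{sum}, $\mathcal I_i$ is bounded and $\mathcal M_h$ is a norm limit of finite rank operators. The weakly singular operator $\mathcal I_i$ is compact for the supremum norm, which controls the low spherical harmonics on the collars $-1<t<0$. The high harmonics come only from large $\ell$ and are uniformly small. So $\mathcal I_i$ is compact on $X_i$.

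For a hole with center $y$, the $\ell$-th term of the field of $b$ is $r^{\mu_\ell}b_\ell(\xi-y)|\xi-y|^{-2\mu_\ell}$, with $b_\ell$ viewed as a homogeneous polynomial. For the outer sphere it is $r^{\mu_\ell}b_\ell(\xi)$. On $\C^N$ we have $|b_\ell(\zeta)|\le C^{\ell+1}|\zeta|^\ell\|b_\ell\|_B$. So the series converges like $\sum(Cr)^\ell$ on complex balls about the other centers, of radius independent of $r$. For the field of a hole, the same holds near infinity after a Kelvin transform. The sequence $\mathcal M_{h'h}b$ consists of the homogeneous Taylor terms there, multiplied by $r^{\mu_\ell}$. This proves that $\mathcal O_h$ and $\mathcal M_{h'h}$ are bounded.

Finally, $\Phi_i$ is a translation near each hole and is the identity outside a fixed ball. So $x$ enters $\mathcal O_h$, $\mathcal M_h$ and $\mathcal M_{h'h}$ only through holomorphic fields as above. For small complex $x$, the kernel
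\[
c_0\big[(\Phi_i\xi-\Phi_i\xi')\cdot(\Phi_i\xi-\Phi_i\xi')\big]^{-\sigma}\det D\Phi_i(\xi')
\]
of $\mathcal I_i$ is holomorphic in $x$ and is $O(|\xi-\xi'|^{-2\sigma})$. For $\xi$ in a collar, it differs from the kernel at $x=0$ by a smooth kernel. This proves the claim.

\smallskip
\textbf{Step 4: the matching system.} The unknown is $U=((u_i),(a_h))\in\mathcal X=\prod_iX_i\times\prod_hY$. Put $b_h=\mathcal S(T_h;a_h,a_{\bar h})$, and consider
\begin{equation}\label{system}
u_i=\mathcal I_i(u_i^p)+\sum_h\mathcal O_hb_h,\qquad a_h=\mathcal M_h(u_i^p)+\sum_{h'\ne h}\mathcal M_{hh'}b_{h'} .
\end{equation}
Here $h,h'$ run over the boundary spheres of the body $i$. We write \eqref{system} as $U=\mathcal F(x,T,U)$.

A real solution of \eqref{system} defines a function $w\in L^q(\R^N)$, given by the $u_i$ on the bodies and by Proposition \ref{neckprop} on the necks. By induction on the number of pieces in the region concerned, $a_h$ describes the potential of $w^p1_{\{t<0\}}$ and $b_h$ describes the potential of $w^p1_{\{t>0\}}$. Hence $w=I(w^p)$.

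Conversely, define $U_k$ by
\[
u_i=u_k^{[i]}\circ\Phi_i,\qquad a_{h,\ell}=\int_{-\infty}^0e^{\mu_\ell t}A_\ell\mathbf u_k(t)^p\,dt .
\]
Define $U^0$ in the same way from the $w_i$, with $x=0$. Then $U_k\to U^0$ in $\mathcal X$. On the bodies and collars this follows from smooth convergence. For $t<-1$ it follows from weak convergence and the bound $\|A_\ell\|_{L^1\to B}\lesssim\mu_\ell^C$.

The norms $\|\mathbf w_i(t)\|_B$ decay at both ends of the cylinder, so the components $a_h^0$ of $U^0$ tend to $0$ as $r\to0$. So does $\limsup_k\|u_k\|_{L^q(\text{necks})}$, because $\|u_k\|_q^q\to\sum\|w_i\|_q^q$. We fix $r$ so small that Proposition \ref{neckprop} applies near $U^0$ and that the errors from Step 2 are supported inside the bodies. By uniqueness, $u_k$ coincides on each neck with the solution of \eqref{neck} given there. Therefore
\begin{equation}\label{approx}
\|U_k-\mathcal F(x_k,T_k,U_k)\|\lesssim\varepsilon_k,\qquad U^0=\mathcal F(0,\infty,U^0).
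\end{equation}

\smallskip
\textbf{Step 5: finite dimensional reduction.} The derivative of $\mathcal S(\infty;\cdot)$ is compact, since its $\ell$-th component has finite rank and norm $O(\|A_\ell\|/\mu_\ell)$. By Step 3, $\mathcal L=1-D_U\mathcal F(0,\infty,U^0)$ is Fredholm of index zero. Choose real linear maps $\Lambda:\mathcal X\to\R^\iota$ and $\Lambda':\R^\iota\to\mathcal X$, bounded and such that $\mathcal L+\Lambda'\Lambda$ is invertible. For $P=(x,\tilde x,T)$ consider
\[
U-\mathcal F(x,T,U)+\Lambda'\Lambda(U-U^0)=\Lambda'\tilde x .
\]
This is a fixed point equation for $U'=U-U^0$ in $\mathcal D_6(\mathcal X)$. By Proposition \ref{neckprop}(2), the map has size $O(\rho+T_0^{-1}+\|U'\|^2)$ and Lipschitz constant $O(\rho+T_0^{-1}+\|U'\|)$. For small $\rho$ and large $T_0$ we obtain a solution $U(P)$ in $\mathcal D_6(\mathcal X)$, which is real for real $P$. Thus
\[
G(P)=\Lambda(U(P)-U^0)-\tilde x
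\]
is a tuple of Dulac functions, and $U(P)$ solves \eqref{system} whenever $G(P)=0$.

Put $P_k=(x_k,\Lambda(U_k-U^0),T_k)$. The same contraction, at the fixed parameter $P_k$, and \eqref{approx} give
\begin{equation}\label{reduced}
\|U_k-U(P_k)\|+|G(P_k)|\lesssim\varepsilon_k .
\end{equation}
Along a subsequence, $\log(1/\varepsilon_k)/\langle T_k\rangle$ either tends to infinity or is bounded.

\smallskip
\textbf{Step 6: the ratio tends to infinity.} Theorem \ref{loj} gives zeros $Q_k$ of $G$ with $|P_k-Q_k|\lesssim\varepsilon_k^\theta$, where we may take $\theta\le1$. By \eqref{reduced} and Cauchy's estimate, $\|U_k-U(Q_k)\|\lesssim\varepsilon_k^\theta$. Let $w^{(k)}$ be the solution defined by $U(Q_k)$. It is bounded in $L^q$, and $|w^{(k)}|\le e^{C\langle T_k\rangle}$. By scaling and Schauder estimates, $|\nabla w^{(k)}|\le e^{C\langle T_k\rangle}$.

Let $\Theta$ map the partition for $P_k$ to the partition for $Q_k$. We take it to be the identity in the coordinates $\Sigma_i$, and linear in $t$ on the finite necks. By Proposition \ref{neckprop}(1),
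\[
|\Theta\xi-\xi|+|w^{(k)}(\Theta\xi)-u_k(\xi)|\le e^{C\langle T_k\rangle}\varepsilon_k^\theta\qquad(|\xi|\le1/r).
\]
On the infinite neck, $w^{(k)}-u_k$ is $O(\varepsilon_k^\theta)$ in the weighted norm of \eqref{decay}, and hence in $L^q$. Altogether
\[
\|u_k-w^{(k)}\|_q\le e^{C\langle T_k\rangle}\varepsilon_k^\theta\le\varepsilon_k^{\theta/2}
\]
for large $k$. This is alternative (1).

\smallskip
\textbf{Step 7: the ratio is bounded.} In this case some finite neck has length $L\ge c\log(1/\varepsilon_k)$. Let $D$ be the ball bounded by its middle sphere. Put $u_k'=1_Du_k$ and $u_k''=u_k-u_k'$. Each part contains a nontrivial profile, and
\[
\res(u_k')+\res(u_k'')\lesssim\varepsilon_k+\|I((u_k')^p)\|_{L^q(D^c)}+\|I((u_k'')^p)\|_{L^q(D)}.
\]
By \eqref{decay}, the $L^q$ norm of $u_k$ on the middle half of the neck is $O(e^{-cL})$. The rest of each source lies at cylindrical distance at least $L/4$ from the region where its potential is measured. At such distances the kernel is $O(e^{-\sigma|t-t'|})$, and H\"older's inequality again gives $O(e^{-cL})$. Since $e^{-cL}$ is at most a positive power of $\varepsilon_k$, alternative (2) holds.

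In both cases the change of $u_k$ in Step 2 is absorbed by decreasing $\theta$.
\end{proof}

\section{Quantitative profile decomposition}\label{sec6}

\begin{proposition}\label{seq}
Let $u_k$ and $\varepsilon_k$ be as in Proposition \ref{dicho}. Along a subsequence, there are $\theta>0$, $\nu\ge0$ and solutions $w_{1,k},\dots,w_{\nu,k}$, bounded in $L^q$, such that
\begin{equation}\label{seqest}
\Big\|u_k-\sum_iw_{i,k}\Big\|_q+\sum_{i\ne j}\|w_{i,k}w_{j,k}\|_{q/2}\lesssim\varepsilon_k^\theta .
\end{equation}
\end{proposition}

\begin{proof}[\bf Proof of Proposition \ref{seq}]
We use induction on the integer part of $\limsup\|u_k\|_q^q/e_0$. In alternative (1) of Proposition \ref{dicho} there is nothing to prove. In alternative (2), this integer is smaller for both $u_k'$ and $u_k''$. Apply the induction hypothesis to them, with $\varepsilon_k^\theta$ in place of $\varepsilon_k$. We obtain solutions $w_i'$ and $w_j''$, and it remains to estimate the products $w_i'w_j''$.

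Expanding the square of $\sum_jw_j'$ gives
\[
|w_i'|\le\Big|\sum_jw_j'\Big|+\sum_{j\ne j'}|w_j'w_{j'}'|^{1/2}.
\]
So $|w_i'|\le|u_k'|+\eta_k'$, where $\|\eta_k'\|_q$ is bounded by a positive power of $\varepsilon_k$. The same holds for $w_j''$ and $u_k''$. Since $u_k'u_k''=0$, H\"older's inequality gives \eqref{seqest} with a smaller $\theta$.
\end{proof}

\begin{proof}[\bf Proof of Theorems \ref{main} and \ref{escobar}]
Let $\mathrm d(f)$ be the infimum of the left-hand side of \eqref{mainest} over all finite families of nontrivial critical points. If $\Gamma(f)=0$, then $f$ is itself a critical point and there is nothing to prove. So if Theorem \ref{main} fails, there are $f_k$ with
\[
\|f_k\|_{D_\alpha}^2\le E,\qquad\mathrm d(f_k)\ge k\,\Gamma(f_k)^{1/k}>0 .
\]
The empty family shows that $\mathrm d(f_k)\le\sqrt E+E$. Hence $\Gamma(f_k)\to0$.

The traces $u_k=\tau_mf_k$ are bounded in $L^q$, and $\res(u_k)\lesssim\Gamma(f_k)$. Take the solutions $w_i=w_{i,k}$ from Proposition \ref{seq}, discard those that vanish, and put $W_i=\tau_m^*(w_i^p)$. Every mixed monomial in $(\sum w_i)^p$ contains a product $w_iw_j$ with $i\ne j$. Therefore
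\[
\Big\|f_k-\sum_iW_i\Big\|_{D_\alpha}\le\Gamma(f_k)+C\Big\|u_k^p-\sum_iw_i^p\Big\|_{q/p}\lesssim\Gamma(f_k)^\theta .
\]
For $i\ne j$ we also have
\[
|\langle W_i,W_j\rangle_{D_\alpha}|\le\int|w_i|^p|w_j|\le\|w_i\|_q^{p-1}\|w_iw_j\|_{q/2}\lesssim\Gamma(f_k)^\theta .
\]
These two estimates control all three terms in \eqref{mainest}. So $\mathrm d(f_k)\lesssim\Gamma(f_k)^\theta$ along a subsequence, which is a contradiction for large $k$.

The argument uses only that the trace is a bounded map from a Hilbert space to $L^q(\R^N)$ whose composition with its adjoint is $I$. It therefore also proves Theorem \ref{escobar}.
\end{proof}

\end{document}
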